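\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Regularity of Axially Symmetric Navier--Stokes Flows\\ with a Critical Bound on the Radial Velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an axially symmetric strong solution of the Navier--Stokes equations in $\R^3$, with $rv^\theta$ initially bounded, does not blow up as long as its radial velocity satisfies
\[
|v^r(r,z,t)|\le \frac{M}{r}
\]
near the axis. The constant $M$ is arbitrary, the swirl may be large, and no bound is assumed on the axial velocity. We also prove a Liouville theorem for the boundary layer equations of a round jet, on which the regularity result is based.

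Regularity was known when such a bound holds for the whole velocity \cite{CSTY,KNSS}, or for its axial component \cite{LZ11}. For the radial component, X. Pan \cite{Pan} and Z. Zhang \cite{ZZ} treated the one-sided bound $v^r\ge -M/r$, with the restrictions $M\le 1$ and $M<2$ respectively.
\end{abstract}

\section{Introduction}

This paper concerns the regularity of solutions of the Navier--Stokes equations
\begin{equation}\label{NS}
\pa_t v+v\cdot\nabla v+\nabla p=\Delta v,\qquad \dv v=0,\qquad v(\cdot,0)=v_0
\end{equation}
in $\R^3\times[0,T)$ which are axially symmetric:
\[
v=v^r(r,z,t)e_r+v^\theta(r,z,t)e_\theta+v^z(r,z,t)e_z .
\]
Here $x=(x',z)\in\R^2\times\R$ and $r=|x'|$. By a strong solution we mean a solution in $C([0,T);H^2(\R^3))$, with pressure $p=R_iR_j(v_iv_j)$, where the $R_i$ are the Riesz transforms. We write $b=v^re_r+v^ze_z$ and introduce the stream function
\begin{equation}\label{psi}
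\psi(r,z,t)=\int_0^r v^z(s,z,t)\,s\,ds,\qquad \pa_r\psi=rv^z,\qquad \pa_z\psi=-rv^r .
\end{equation}
The quantity $\Gamma=rv^\theta$ solves
\begin{equation}\label{Gamma}
\pa_t\Gamma+b\cdot\nabla\Gamma+\frac2r\pa_r\Gamma=\Delta\Gamma
\end{equation}
and obeys the maximum principle. Thus the scale invariant bound $|v^\theta|\le C/r$ is inherited from the initial data.

In 1968, Ladyzhenskaya \cite{La} and Ukhovskii and Yudovich \cite{UY} proved global regularity for $v^\theta=0$. With swirl the problem is open. Chen, Strain, Tsai and Yau \cite{CSTY} and Koch, Nadirashvili, Seregin and \v{S}ver\'ak \cite{KNSS} excluded blow-up when $|v|\le C/r$. Lei and Zhang \cite{LZ11} relaxed this to $v\in L^\infty_t BMO^{-1}$. Their theorem applies whenever $\psi/r$ is bounded, and so it covers the one-component condition $|v^z|\le C/r$; see also \cite{CFZ}. Regularity also follows if $\Gamma$ vanishes on the axis at a power or suitable logarithmic rate \cite{CFZ,LZ17,Wei,Pal}.

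Less is known about the radial component. Integral criteria of Serrin type for $r^dv^r$ with $d<1$ were found in \cite{NP,KPZ}, and Q. S. Zhang \cite{QZ} recently treated the condition $v^r\ge -C/\sqrt{T-t}$. At the endpoint $rv^r\in L^\infty$, the results known to us restrict the size of the inflow: Pan \cite{Pan} assumes $rv^r\ge-1$, and Z. Zhang \cite{ZZ} assumes $rv^r\ge -M$ with $M<2$.

The number $2$ is a real threshold for the linear equation \eqref{Gamma}. A stronger inflow reverses the drift $2/r$, and $\Gamma$ then has no uniform modulus of continuity at the axis, even though $b$ is divergence free. An example is given in the Appendix. In it, the incoming fluid escapes through a long thin jet along the axis, where $\psi/r$ is large. To remove the restriction on $M$, one has to show that the Navier--Stokes equations do not produce such jets.

We now state our results. The first deals with the equations that govern a long thin jet:
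\begin{equation}\label{BL}
\pa_t w+\dv_y(uw)+\pa_z(w^2)=\Delta_y w,\qquad \dv_y u+\pa_z w=0 .
\end{equation}
Here $(y,z)\in\R^2\times\R$, $w$ is a scalar, and $u$ takes values in $\R^2$. There is no diffusion in $z$ and no evolution equation for $u$. We put
\[
D_R=\{(y,z,t):\ |y|<R,\ |z|<R,\ -R^2<t<0\}.
\]
The second result, which is the main one, settles the endpoint $rv^r\in L^\infty$.

\begin{theorem}\label{ThmL}
Let $(u,w)$ solve \eqref{BL} in $\R^3\times(-\infty,0)$ in the sense of distributions. Assume that, for some positive constants $M,A,C_0,m$:

(I) $|u|\le M/|y|$;

(II) $w=\dv_y a$ for a vector field $a$ with $|a|\le A$;

(III) $\int_{D_R}\big(w^4+|\nabla_yw|^2\big)\le C_0R^m$ for all $R\ge1$.

\noindent Then $w=0$.
\end{theorem}

\begin{theorem}\label{ThmM}
Let $0<T<\infty$ and let $v$ be an axially symmetric strong solution of \eqref{NS} on $[0,T)$ with $rv_0^\theta\in L^\infty(\R^3)$. Suppose that, for some $M<\infty$ and $r_0>0$,
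\begin{equation}\label{hyp}
|v^r(r,z,t)|\le \frac Mr\qquad\text{for } 0<r\le r_0,\ z\in\R,\ 0\le t<T .
\end{equation}
Then $v$ is bounded in $\R^3\times[0,T)$, and it extends as a strong solution beyond $T$.
\end{theorem}

In particular, $rv^r$ must be unbounded near the axis as a first singular time is approached. Our proof uses both sides of \eqref{hyp}. It does not decide whether the lower bound alone is enough for $M\ge2$.

The method comes from the work of Li and Zhang \cite{LiZ} on equations with a repulsive inverse square potential. Following \cite{WZ}, they observe that the potential term in the Caccioppoli inequality bounds the solution on one cylinder by a fraction of its size on a larger one. Iteration gives decay, with no smoothness required of the coefficients. This does not apply to the equation of $v^\theta$, whose potential $(1+rv^r)/r^2$ may be negative. We apply it to the axial velocity of the jet instead. For the truncation $(w-\lambda)_+$, condition (II) supplies a repulsive potential of size at least $c\lambda^2$. This is the inverse square of the width $1/\lambda$ that (II) allows to a jet of speed $\lambda$. The iteration then forces the truncation to vanish, which gives Theorem \ref{ThmL}.

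To deduce Theorem \ref{ThmM}, we suppose that $K=\sup|\psi|/r$ becomes large and rescale the flow on cylinders which are $K$ times longer than they are wide. The pressure and the swirl drop out, and a nonzero solution of \eqref{BL} remains. Reducing regularity to a Liouville theorem is the scheme of \cite{KNSS}. An anisotropic limit in which the swirl drops out was used recently by Constantin, Ignatova and Vicol \cite{CIV}, who assume anisotropic bounds on both $v^r$ and $v^z$. Here the aspect ratio is determined by the solution, and the necessary bounds on $v^z$ have to be proved.

Section 2 contains the proof of Theorem \ref{ThmL}. In Section 3 we establish an energy inequality on long cylinders which is uniform in the aspect ratio. Theorem \ref{ThmM} is proved in Section 4. The Appendix states the known results that we use and gives two explicit examples.

\section{Boundary Layer Case}

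Throughout this section, $(u,w)$ is as in Theorem \ref{ThmL}. The symbols $\nabla$, $\dv$, $\Delta$ act on $y$ only, and local spaces refer to $\R^3\times(-\infty,0]$.

The drift $u$ need not be square integrable, and no derivative of $w$ in $z$ is assumed. So the Caccioppoli inequality requires a proof. We use commutators in the manner of Constantin, E and Titi \cite{CET}, but mollify only in $y$. The divergence condition then provides the regularity in $z$.

Fix $0\le\eta\in C_0^\infty(\{|y|<1\})$ with integral one, and set $\eta_\ep=\ep^{-2}\eta(\cdot/\ep)$. Let $g_\ep$ denote the convolution of $g$ with $\eta_\ep$ in $y$. Define
\[
\rho^\ep=(uw)_\ep-u_\ep w_\ep,\qquad \sigma^\ep=(w^2)_\ep-(w_\ep)^2 .
\]

\begin{lemma}\label{Comm}
For each $\ep>0$, $w_\ep$ is bounded and Lipschitz in $(y,z)$, uniformly in $t$. As $\ep\to0$,
\begin{equation}\label{comm}
\rho^\ep\to0\ \text{ in }L^2_\loc,\qquad \sigma^\ep\to0\ \text{ in }L^2_\loc,\qquad \sigma^\ep\pa_zw_\ep\to0\ \text{ in }L^1_\loc .
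\end{equation}
\end{lemma}

\begin{proof}
Write $\langle g\rangle$ for the average of $g(\cdot,z,t)$ over the disc of center $y$ and radius $\ep$. Put
\[
G^\ep=\langle|\nabla w|^2\rangle,\qquad \vartheta^\ep=\frac{\ep}{\ep+|y|}.
\]
By (I) and the Sobolev--Poincar\'e inequality in the plane,
\begin{equation}\label{avg}
\langle|u|^{3/2}\rangle^{2/3}\le CM\frac{\vartheta^\ep}{\ep},\qquad
\langle|w-w_\ep(y)|^3\rangle^{1/3}\le C\ep\,(G^\ep)^{1/2}.
\end{equation}
From (II) we get $|w_\ep|\le CA/\ep$ and $|\nabla w_\ep|\le CA/\ep^2$. Since $\pa_zw_\ep=-\dv u_\ep$, we also have
\begin{equation}\label{dz}
|\pa_zw_\ep|\le CM\vartheta^\ep\ep^{-2}.
\end{equation}
This proves the first assertion. Next,
\begin{align*}
\rho^\ep(y)&=\int\eta_\ep(y-y')\,u(y')\big(w(y')-w_\ep(y)\big)\,dy',\\
\sigma^\ep(y)&=\int\eta_\ep(y-y')\big(w(y')-w_\ep(y)\big)^2dy' .
\end{align*}
H\"older's inequality, \eqref{avg} and \eqref{dz} give
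\[
|\rho^\ep|^2\le CM^2\vartheta^\ep G^\ep,\qquad |\sigma^\ep\pa_zw_\ep|\le CM\vartheta^\ep G^\ep .
\]
Now $G^\ep\to|\nabla w|^2$ in $L^1_\loc$, while $0\le\vartheta^\ep\le1$ and $\vartheta^\ep\to0$ almost everywhere. Hence $\vartheta^\ep G^\ep\to0$ in $L^1_\loc$, which gives the first and third limits in \eqref{comm}. The second holds because $w\in L^4_\loc$.
\end{proof}

\begin{lemma}\label{Cacc}
Let $\lambda>0$ and $f=(w-\lambda)_+$. Let $0\le\phi\in C_0^\infty(\R^3\times(-\infty,0])$ be independent of $y$ near $y=0$. Then
\begin{equation}\label{cacc}
\int|\nabla f|^2\phi\le\frac12\int f^2\big(\pa_t\phi+\Delta\phi+u\cdot\nabla\phi+w\,\pa_z\phi\big).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\phi$ vanishes near $t=0$. Mollifying \eqref{BL}, we obtain
\[
\pa_tw_\ep+u_\ep\cdot\nabla w_\ep+w_\ep\pa_zw_\ep-\Delta w_\ep=-\dv\rho^\ep-\pa_z\sigma^\ep .
\]
The field $(u_\ep,w_\ep)$ is bounded and divergence free in $\R^3$. By Lemma \ref{Comm}, locally $w_\ep\in L^2_tH^1_{y,z}$ and $\pa_tw_\ep\in L^2_tH^{-1}_{y,z}$. We may therefore test with $F\phi$, where $F=(w_\ep-\lambda)_+$. This yields
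\begin{align*}
\int|\nabla F|^2\phi={}&\frac12\int F^2\big(\pa_t\phi+\Delta\phi+u_\ep\cdot\nabla\phi+w_\ep\pa_z\phi\big)\\
&+\int\rho^\ep\cdot\nabla(F\phi)+\int\sigma^\ep\,\pa_z(F\phi).
\end{align*}
Both $F$ and $\nabla F$ are bounded in $L^2_\loc$, and $|\pa_zF|\le|\pa_zw_\ep|$. So the second line tends to zero by \eqref{comm}. Moreover $w_\ep\to w$ and $F\to f$ in $L^4_\loc$. Also $u_\ep\to u$ in $L^2$ on the support of $\nabla\phi$, which stays away from $y=0$. Lower semicontinuity of the left side gives \eqref{cacc}.

For general $\phi$, apply this to $\phi\,h_k(t)$, where $h_k$ is smooth, nonincreasing, zero near $t=0$, and $h_k\uparrow1$ on $(-\infty,0)$. The term containing $h_k'$ is nonpositive. We drop it and let $k\to\infty$.
\end{proof}

The next lemma provides the repulsive potential, namely $\lambda w/(4A^2)$.

\begin{lemma}\label{Abs}
With $f$ as above and $\chi\in C_0^\infty(\R^3\times(-\infty,0])$,
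\begin{equation}\label{abs}
\int\frac{\lambda w}{4A^2}\,(f\chi)^2\le\int|\nabla(f\chi)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For almost every $(z,t)$, the function $(f\chi)^2$ has compact support and lies in $W^{1,1}\cap L^2(\R^2)$. So it can be used as a test function in (II). Since $w\ge\lambda$ wherever $f\ne0$,
\[
\int w(f\chi)^2=-2\int f\chi\;a\cdot\nabla(f\chi)
\le 2A\Big(\frac1\lambda\int w(f\chi)^2\Big)^{1/2}\Big(\int|\nabla(f\chi)|^2\Big)^{1/2}.
\]
This is \eqref{abs}.
\end{proof}

We can now run the iteration, as in \cite[Lemma 3.1]{LiZ}.

\begin{proof}[Proof of Theorem \ref{ThmL}]
Fix $\lambda>0$ and set $I(R)=\int_{D_R}wf^2$. Since $0\le wf^2\le w^4/\lambda$, (III) gives
\begin{equation}\label{growth}
I(R)\le C_0\lambda^{-1}R^m,\qquad R\ge1 .
\end{equation}
Let $\chi$ be a product of standard cut-off functions of $|y|/R$, $z/R$ and $t/R^2$, equal to $1$ on $D_R$ and to $0$ outside $\overline{D_{2R}}$. On the support of $\nabla\chi$ we have $|u|\le M/R$. By Lemma \ref{Abs}, and Lemma \ref{Cacc} with $\phi=\chi^2$,
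\begin{align*}
\frac{\lambda}{4A^2}I(R)&\le2\int|\nabla f|^2\chi^2+2\int f^2|\nabla\chi|^2\\
&\le\frac{C(1+M)}{R^2}\int_{D_{2R}}f^2+\frac CR\int_{D_{2R}}wf^2 .
\end{align*}
As $f^2\le wf^2/\lambda$, there is $C_1=C_1(\lambda,M,A)\ge1$ such that
\[
I(R)\le \frac{C_1}{R}\,I(2R),\qquad R\ge1 .
\]
Take $R\ge2^{m+1}C_1$. Iterating $k$ times and using \eqref{growth},
\[
I(R)\le2^{-(m+1)k}I(2^kR)\le2^{-k}C_0\lambda^{-1}R^m .
\]
Letting $k\to\infty$ gives $I(R)=0$. Thus $w\le\lambda$ for every $\lambda>0$, that is, $w\le0$. The pair $u(y,-z,t)$, $-w(y,-z,t)$ satisfies the same hypotheses. Hence $w=0$.
\end{proof}

\section{An Energy Inequality on Long Cylinders}

From now on $v$ is as in Theorem \ref{ThmM}, and $\nabla$ is again the full gradient. Let $v'=v^re_r+v^\theta e_\theta$ be the horizontal velocity. By \eqref{hyp} and Lemma \ref{Known}, we may enlarge $M$ so that $M\ge1$ and
\begin{equation}\label{vh}
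|v'|\le\frac{M}{\min\{r,1\}}\qquad\text{in }\R^3\times[0,T).
\end{equation}
In this section we fix $t_*\in[T/2,T)$ and a number $K\ge M$ such that
\begin{equation}\label{K}
|\psi|\le Kr\qquad\text{in }\R^3\times[0,t_*].
\end{equation}
For $R>0$, $z_0\in\R$ and $0<t_0\le t_*$, define the long cylinders
\[
Z_R=\{x:\ r<R,\ |z-z_0|<KR\},\qquad Q_R=Z_R\times\big(\max\{t_0-R^2,0\},\,t_0\big).
\]
Note that $|Q_R|\le CKR^5$. Put $R_0=\frac18\min\{1,\sqrt T\}$. The constants $C$ below may depend on $M$, $T$, $\|v_0\|_{L^2}$ and $\|v\|_{L^\infty(\R^3\times[0,T/2])}$. They never depend on $K$ or $t_*$.

\begin{proposition}\label{Energy}
If $R\le R_0$, $z_0\in\R$ and $T/2\le t_0\le t_*$, then
\begin{equation}\label{energy}
\sup_{t_0-R^2\le t\le t_0}\int_{Z_R}|v|^2dx+\int_{Q_R}|\nabla v|^2+\frac1{K^2}\int_{Q_R}\big(|v|^4+p^2\big)\le CK^3R .
\end{equation}
\end{proposition}

It is known that a bound such as \eqref{K} controls the scaled energies on ordinary parabolic cylinders; see \cite{Ser}. What we need is the exact power of $K$ in \eqref{energy}, which is that of a jet with radius $R$, length $KR$ and speed $K/R$. We start with two lemmas.

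\begin{lemma}\label{Interp}
For $R\le1$ we have
\begin{equation}\label{interp}
\int_{Q_R}|v|^4\le CK^2\int_{Q_{2R}}|\nabla v|^2+CK^5R .
\end{equation}
Moreover,
\begin{equation}\label{global}
\int_0^{t_*}\!\!\int_{\R^3}|v|^4\le CK^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $(z,t)$ and any $R>0$. Let $\xi(r)$ be a cut-off function equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$, with $|\xi'|\le C/R$. By \eqref{psi} and \eqref{K},
\begin{align*}
\int_0^\infty(v^z)^4\xi^4\,r\,dr&=-\int_0^\infty\psi\,\pa_r\big((v^z)^3\xi^4\big)\,dr\\
&\le K\int_0^\infty\Big(3(v^z)^2|\pa_rv^z|\,\xi^4+4|v^z|^3\xi^3|\xi'|\Big)r\,dr .
\end{align*}
Young's inequality gives
\begin{equation}\label{slice}
\int_{r<R}(v^z)^4dx'\le CK^2\int_{r<2R}|\nabla v|^2dx'+CK^4R^{-2}.
\end{equation}
Axial symmetry implies $|v'|/r=|\pa_\theta v|/r\le|\nabla v|$. Hence, by \eqref{vh},
\begin{equation}\label{hor}
|v'|^4\le M^2|\nabla v|^2\ \text{ for }r\le1,\qquad |v'|^4\le M^2|v|^2\ \text{ for }r\ge1 .
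\end{equation}
Integrating \eqref{slice} and \eqref{hor} proves \eqref{interp}. For \eqref{global}, let $R\to\infty$ in \eqref{slice}, and use \eqref{hor} and the energy identity.
\end{proof}

Define
\[
N=\sup\Big\{\frac1{K^5R}\int_{Q_R}|v|^4:\ R>0,\ z_0\in\R,\ 0<t_0\le t_*\Big\}.
\]
This number is finite, by \eqref{global} for large $R$, and by the boundedness of $v$ on $[0,t_*]$ for small $R$.

\begin{lemma}\label{Press}
On every long cylinder, $\int_{Q_R}p^2\le CNK^5R$.
\end{lemma}

\begin{proof}
Write $p=p_1+p_2$, where $p_1=R_iR_j(v_iv_j\mathbf 1_{Z_{2R}})$. The Riesz transforms are bounded on $L^2$, so
\[
\int_{Q_R}p_1^2\le C\int_{Q_{2R}}|v|^4\le CNK^5R .
\]
The distance from $Z_R$ to the complement of $Z_{2R}$ is at least $R$. Hence, for $x\in Z_R$ and $\ell_k=2^kR$,
\[
|p_2(x,t)|\le C\sum_{k\ge1}q_k(x,t),\qquad q_k(x,t)=\ell_k^{-3}\int_{B(x,\ell_k)}|v(\tilde x,t)|^2d\tilde x .
\]
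We have $q_k^2\le C\ell_k^{-3}\int_{B(x,\ell_k)}|v|^4$ and $B(x,\ell_k)\subset Z_{2\ell_k}$. For each $\tilde x$, the set $Z_R\cap B(\tilde x,\ell_k)$ has measure at most $2\pi R^2\ell_k$. By Fubini's theorem,
\[
\int_{Q_R}q_k^2\le C\frac{R^2}{\ell_k^2}\int_{Q_{2\ell_k}}|v|^4\le C\,2^{-k}NK^5R .
\]
Summing the $L^2$ norms over $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Energy}]
Let $R\le2R_0$ and $t_0\ge T/2$, so that $2R<1$ and $t_0-4R^2>0$. Let $\phi$ be a product of standard cut-off functions of $r/R$, $(z-z_0)/(KR)$ and $(t-t_0)/R^2$. We take $\phi=1$ on $Q_R$, and $\phi=0$ near the parabolic boundary of $Q_{2R}$. For $t\le t_0$, the local energy identity reads
\[
\int|v|^2\phi\,dx\,\Big|_{t}+2\int^t\!\!\!\int|\nabla v|^2\phi
=\int^t\!\!\!\int\Big[|v|^2(\pa_t\phi+\Delta\phi)+(|v|^2+2p)(v^r\pa_r\phi+v^z\pa_z\phi)\Big].
\]
Since $\pa_r\phi$ is supported in $R\le r\le2R$, \eqref{vh} gives
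\[
|\pa_t\phi|+|\Delta\phi|+|v^r\pa_r\phi|\le\frac C{R^2},\qquad |\pa_z\phi|\le\frac C{KR}.
\]
By Lemma \ref{Press}, $X:=\int_{Q_{2R}}(|v|^4+p^2)\le CNK^5R$. H\"older's inequality now yields
\begin{equation}\label{loc}
\begin{split}
\sup_{t_0-R^2\le t\le t_0}\int_{Z_R}|v|^2dx+\int_{Q_R}|\nabla v|^2
&\le\frac C{R^2}X^{1/2}(KR^5)^{1/2}+\frac C{KR}X^{3/4}(KR^5)^{1/4}\\
&\le C\big(1+N^{3/4}\big)K^3R .
\end{split}
\end{equation}

It remains to bound $N$. Consider the quotient in its definition.
\begin{itemize}
\item If $R\ge R_0$, it is at most $C$ by \eqref{global}.
\item If $R\le R_0$ and $t_0\le T/2$, it is at most $C$ because $v$ is bounded on $[0,T/2]$.
\item If $R\le R_0$ and $t_0\ge T/2$, it is at most $C(1+N^{3/4})$, by \eqref{interp} and by \eqref{loc} with radius $2R$.
\end{itemize}
Therefore $N\le C(1+N^{3/4})$. Since $N$ is finite, $N\le C$. Now \eqref{energy} follows from \eqref{loc} and Lemma \ref{Press}.
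\end{proof}

\section{Navier--Stokes Case}

The main step in the proof of Theorem \ref{ThmM} is the following statement.

\begin{proposition}\label{Stream}
The function $\psi/r$ is bounded in $\R^3\times[0,T)$.
\end{proposition}

\begin{proof}
We argue by contradiction, in four steps.

\medskip
\noindent\textbf{Step 1. Rescaling.} Fix $r$ and $t$, and let $g(z)=\psi(r,z,t)/r$. By \eqref{psi} and the Cauchy--Schwarz inequality, $\int g^2dz\le\|v_0\|_{L^2}^2$. By \eqref{vh}, $g$ is Lipschitz with constant $\Lambda=M/\min\{r,1\}$. So $|g|\ge|g(z)|/2$ on an interval of length $|g(z)|/\Lambda$ around any point $z$, and it follows that
\begin{equation}\label{crude}
\Big|\frac\psi r\Big|^3\le\frac{4M\|v_0\|_{L^2}^2}{\min\{r,1\}} .
\end{equation}
Also $|\psi|/r\le r\|v(t)\|_{L^\infty}$. Thus $\psi/r$ is bounded on $\R^3\times[0,s]$ for each $s<T$.

Suppose it is unbounded on $[0,T)$. Take $s_n\uparrow T$, and let $K_n\to\infty$ be the supremum of $|\psi|/r$ over $\R^3\times[0,s_n]$. Choose $(r_n,z_n,t_n)$ with $t_n\le s_n$ and
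\begin{equation}\label{pick}
|\psi(r_n,z_n,t_n)|\ge\tfrac12K_nr_n .
\end{equation}
Then $t_n\to T$, and $r_n\to0$ by \eqref{crude}. For large $n$, Section 3 applies with $K=K_n$ and $t_*=t_n$.

For $(y,\zeta,\tau)\in\R^2\times\R\times(-t_n/r_n^2,0]$, set
\[
x'=r_ny,\qquad z=z_n+K_nr_n\zeta,\qquad t=t_n+r_n^2\tau,
\]
and define the following functions of $(y,\zeta,\tau)$:
\[
w_n=\frac{r_n}{K_n}v^z,\qquad u_n=r_nv',\qquad P_n=\frac{r_n^2}{K_n^2}p,\qquad a_n=\frac{\psi}{K_nr}e_r .
\]
Equations \eqref{NS} become $\dv_yu_n+\pa_\zeta w_n=0$ and
\begin{gather}
\pa_\tau w_n+\dv_y(u_nw_n)+\pa_\zeta(w_n^2)+\pa_\zeta P_n=\Delta_yw_n+K_n^{-2}\pa_\zeta^2w_n,\label{wn}\\
\nabla_yP_n=K_n^{-2}\Big(\Delta_yu_n+K_n^{-2}\pa_\zeta^2u_n-\pa_\tau u_n-\dv_y(u_n\otimes u_n)-\pa_\zeta(w_nu_n)\Big).\label{Pn}
\end{gather}
From \eqref{psi}, \eqref{vh} and \eqref{K},
\begin{equation}\label{b1}
w_n=\dv_ya_n,\qquad |a_n|\le1,\qquad |u_n|\le\frac M{|y|}\ \text{ for }|y|\le\frac1{r_n}.
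\end{equation}
Apply Proposition \ref{Energy} with center $(z_n,t_n)$ and radius $r_nR$. Since $dx\,dt=K_nr_n^5\,dy\,d\zeta\,d\tau$, all powers of $K_n$ and $r_n$ cancel. For $R\le R_0/r_n$ we get
\begin{equation}\label{b2}
\sup_{-R^2\le\tau\le0}\int_{|y|,|\zeta|<R}w_n^2\,dy\,d\zeta
+\int_{D_R}\Big(|\nabla_yw_n|^2+w_n^4+\Big|\frac{u_n}{K_n}\Big|^4+P_n^2\Big)\le CR .
\end{equation}

\medskip
\noindent\textbf{Step 2. Compactness.} Let $\varphi\in C_0^\infty(\R^3)$. By \eqref{b1}, $u_n(\tau)$ is bounded in $L^{3/2}_\loc(\R^3)$, uniformly in $\tau$. Then \eqref{wn} and \eqref{b2} show that $\tau\mapsto\int w_n\varphi\,dy\,d\zeta$ is bounded in $H^1(-R^2,0)$ for each $R$. We use the Arzel\`a--Ascoli theorem, the first term of \eqref{b2}, and a diagonal argument. After passing to a subsequence,
\begin{equation}\label{weak}
w_n(\tau)\rightharpoonup w(\tau)\quad\text{in }L^2_\loc(\R^3)\ \text{ for every }\tau\le0,
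\end{equation}
where $w$ is weakly continuous in $\tau\in(-\infty,0]$. We may also assume that $u_n\rightharpoonup u$ in $L^{3/2}_\loc$, $P_n\rightharpoonup P$ in $L^2_\loc$, and $a_n\rightharpoonup a$ weakly-$*$ in $L^\infty_\loc$.

Next we show that $w_n$ converges strongly. Fix $\ep\in(0,1)$ and mollify in $y$ as in Section 2. As in Lemma \ref{Comm}, \eqref{b1} and the divergence condition show that $(w_n)_\ep(\tau)$ is bounded and Lipschitz on compact subsets of $\R^3$, uniformly in $\tau$ and large $n$. By \eqref{weak}, it converges locally uniformly to $w_\ep(\tau)$ for each $\tau$. By bounded convergence, $(w_n)_\ep\to w_\ep$ in $L^2(D_R)$. On the other hand,
\[
\|w_n-(w_n)_\ep\|_{L^2(D_R)}\le\ep\|\nabla_yw_n\|_{L^2(D_{R+1})}\le C\ep\sqrt{R+1}.
\]
Hence $w_n\to w$ in $L^2_\loc$. By the $L^4$ bound, the convergence also holds in $L^3_\loc$. Therefore $u_nw_n\to uw$ and $w_n^2\to w^2$ in the sense of distributions.

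\medskip
\noindent\textbf{Step 3. The limit pressure is zero.} The sequence $u_n/K_n$ tends to zero in $L^{3/2}_\loc$ and is bounded in $L^4_\loc$. So it tends to zero in $L^2_\loc$. The right side of \eqref{Pn} thus tends to zero in the sense of distributions, and $P$ does not depend on $y$. For $L\le R$, \eqref{b2} gives
\[
\pi R^2\int_{-L^2}^0\int_{-L}^LP^2\,d\zeta\,d\tau\le\int_{D_R}P^2\le CR .
\]
Letting $R\to\infty$, we find $P=0$.

Consequently $(u,w)$ solves \eqref{BL}. By \eqref{b1} and \eqref{b2}, it satisfies (I)--(III) with $A=m=1$. Theorem \ref{ThmL} gives $w=0$ almost everywhere. By weak continuity in time, $w(0)=0$.

\medskip
\noindent\textbf{Step 4. Contradiction.} Put
\[
h_n(\zeta)=\frac1{2\pi}\int_{|y|<1}w_n(y,\zeta,0)\,dy=\frac{\psi(r_n,z_n+K_nr_n\zeta,t_n)}{K_nr_n}.
\]
By \eqref{pick}, $|h_n(0)|\ge1/2$. By \eqref{psi} and \eqref{vh}, $|h_n'|=r_n|v^r|\le M$. So $h_n$ has one sign on $|\zeta|\le1/(4M)$, and $|h_n|\ge1/4$ there. Hence
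\[
\Big|\int_{|\zeta|<1/(4M)}\int_{|y|<1}w_n(y,\zeta,0)\,dy\,d\zeta\Big|\ge\frac\pi{4M}.
\]
This contradicts \eqref{weak} at $\tau=0$, since $w(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmM}]
We check the hypothesis of Theorem \ref{LZ}. By \eqref{psi}, $b=\nabla\times B_1$ with $B_1=(\psi/r)e_\theta$. This field is bounded by Proposition \ref{Stream}.

The field $v^\theta e_\theta\in L^2$ is divergence free, so it equals $\nabla\times B_2$ with $B_2=\nabla\times(-\Delta)^{-1}(v^\theta e_\theta)$. Since $|v^\theta|\le\|rv_0^\theta\|_{L^\infty}/r$, the integral of $|v^\theta|$ over any ball of radius $\ell$ is at most $C\ell^2$. This implies a uniform $BMO$ bound for $B_2$. Indeed, on a ball $B(x,\ell)$, the part of $B_2$ generated in $B(x,2\ell)$ has mean modulus at most $C$. The remaining part has gradient at most $C\sum_{k\ge1}(2^k\ell)^{-3}(2^k\ell)^2\le C/\ell$.

Thus $v=\nabla\times(B_1+B_2)$ with $B_1+B_2\in L^\infty(0,T;BMO)$. By Theorem \ref{LZ}, $v$ has no singular point at time $T$. Together with Lemma \ref{Known}(ii), this shows that $v$ is bounded in $\R^3\times[0,T)$. A bounded strong solution can be continued beyond $T$.
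\end{proof}

\section{Appendix}

\subsection{Known Results}

Let $v$ be an axially symmetric strong solution on $[0,T)$, with $T<\infty$ and $rv_0^\theta\in L^\infty$. It is smooth for $t>0$, bounded on $[0,s]$ for each $s<T$, and satisfies the global and local energy identities. In particular it is a suitable weak solution. The following facts are standard.

\begin{lemma}\label{Known}
(i) $|rv^\theta|\le\|rv_0^\theta\|_{L^\infty}$ in $\R^3\times[0,T)$.

(ii) $v$ is bounded on $\{r\ge\delta\}\times[0,T)$ for every $\delta>0$, and on $\{|x|\ge L\}\times[0,T)$ for some $L$.
\end{lemma}

Part (i) is the maximum principle for \eqref{Gamma}; see \cite{CL}. Part (ii) follows from \cite{CKN}. The singular set has zero one-dimensional measure and is invariant under rotations, so it lies on the axis. For large $|x|$ the $\ep$-regularity criterion applies, because $|v|^3+|p|^{3/2}$ is integrable on $\R^3\times(0,T)$.

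We use the theorem of Lei and Zhang in the following form.

\begin{theorem}[\cite{LZ11}]\label{LZ}
Let $v$ be as above. Suppose that $v=\nabla\times B$ with
\[
\sup_{0<t<T}\|B(\cdot,t)\|_{BMO(\R^3)}<\infty .
\]
Then $v$ is regular at every point of $\R^3\times(0,T]$.
\end{theorem}

\subsection{Two Special Solutions}

The first example shows that Theorem \ref{ThmM} cannot be reached by a continuity estimate for \eqref{Gamma} that depends only on $M$. For $M>2$ and $\ep>0$, let
\[
b=-\frac{Mr}{r^2+\ep^2}\,e_r+\frac{2M\ep^2z}{(r^2+\ep^2)^2}\,e_z,\qquad
\Gamma=1-\Big(1+\frac{r^2}{\ep^2}\Big)^{1-M/2}.
\]
Then $\dv b=0$ and $r|b\cdot e_r|\le M$. The function $\Gamma$ is a steady solution of \eqref{Gamma} with $0\le\Gamma\le1$, and it vanishes on the axis. Yet $\Gamma\to1$ at every $r>0$ as $\ep\to0$.

The second example explains why Section 3 is needed. Schlichting's round jet \cite{Sch} is
\[
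w=\frac{8z^3}{(r^2+z^2)^2},\qquad u=\frac{4r(z^2-r^2)}{(r^2+z^2)^2}\,e_r\qquad(z>0,\ r=|y|),
\]
extended by zero to $z<0$. It satisfies (I) and (II), and it solves \eqref{BL} away from the origin, where it is driven by a point force. So the bounds on $v^r$ and $\psi$ do not by themselves exclude it as a limit in Section 4. It is excluded by Proposition \ref{Energy}, since $w\notin L^4_\loc$.

\end{document}
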